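\documentclass{article}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\counterwithin{equation}{section}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\crn}{cr}

\title{Unavoidable knots and links in spatial point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R(L)$ be the least $n$ such that any $n$ points in general position in $\mathbb{R}^3$ span a polygonal copy of the knot or link $L$. Negami proved in 1991 that this Ramsey number exists, and the best upper bound known to us is doubly exponential in the crossing number. We show that $R(L)$ is at most linear in the number of crossings and components of $L$. As a consequence, the largest Ramsey number of a knot with crossing number at most $c$ is $\Theta(c)$.
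\end{abstract}

\section{Introduction}

A finite set $S\subset\mathbb{R}^3$ is in \textit{general position} if no four of its points are coplanar. The segments between its points then form a \textit{rectilinear spatial complete graph}. We say that $S$ \textit{spans} a link $L$ if some union of disjoint cycles of this graph is ambient isotopic to $L$. Knots are links with one component, and we distinguish a link from its mirror image. We write $\crn(L)$ for the crossing number of $L$ and $\mu(L)$ for the number of its components.

Conway and Gordon \cite{CG} showed that every embedding of $K_7$ in space has a knotted cycle. No prescribed knot can be forced in this generality, because the edges themselves may be knotted. With straight edges the situation is different. In 1991, Negami \cite{Ne91} proved that for every link $L$ there is a least integer $R(L)$ such that any $R(L)$ points in general position span $L$. This integer is called the \textit{Ramsey number} of $L$. The theorem was extended to complete bipartite graphs by Miyauchi \cite{Mi}, and to embeddings whose projections are simple drawings by Negami \cite{Ne98}.

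How fast does $R(L)$ grow? Ram\'irez Alfons\'in obtained explicit bounds by locating links in cyclic polytopes; see the survey \cite{RA}. To our knowledge, the best bound available from the literature is $R(K)\le 2^{2^{O(\crn(K))}}$ for a nontrivial knot $K$. It follows from two facts. First, $O(\crn(K))$ points on the moment curve span $K$, as one sees from an arc presentation \cite{BP}. Second, by a theorem of Suk \cite{Suk}, any $2^{2^{O(m)}}$ points contain $m$ points with the order type of the moment curve. The second fact is tight \cite{BMP,EMRS}, so this approach cannot give anything better than a double exponential. Our main result is a linear bound.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that $R(L)\le C(\crn(L)+\mu(L))$ for every link $L$.
\end{theorem}

\noindent This cannot be improved beyond the value of $C$. The connected sum of $n$ trefoils has crossing number at most $3n$ and bridge number $n+1$ \cite{Sch}. Any polygon representing it therefore has at least $2n+2$ vertices, and we obtain the following.

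\begin{corollary}
The maximum of $R(K)$ over all knots $K$ with $\crn(K)\le c$ is $\Theta(c)$.
\end{corollary}

Our starting point is a recent paper of Keszegh, Suk, Tardos, and Zeng \cite{KSTZ} on unavoidable patterns in simple drawings of complete bipartite graphs. The existence of these patterns had been proved in \cite{Ne98} by hypergraph Ramsey theory. The authors of \cite{KSTZ} observed that, once a pair of vertices is fixed, each crossing type is a transitive relation. Labeling vertices by lengths of chains then finds a homogeneous set at polynomial cost. We apply this idea to the orientations of tetrahedra. It allows us to bend a flat band of $m$ strands through an arbitrary point set, using polynomially many points in $m$ at each bend.

A polynomial loss is still too much for Theorem~\ref{main}. We therefore keep only a few thick cables in flat position, and let the strands inside each cable braid in an uncontrolled way. These braids have few crossings, and their inverses can be added to the part of the diagram that remains to be built. Two other ingredients have precedents. Our chains are spatial relatives of the mutually avoiding sets of Aronov et al.\ \cite{AEG}, and as in the work of Pach, Rubin, and Tardos \cite{PRT} we pass to small cells to make most pairs comparable. Planar separators were applied to knot diagrams by Diao, Ernst, Por, and Ziegler \cite{DEPZ} to bound ropelength.

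Section~\ref{sec:chains} finds chains in point sets, and Section~\ref{sec:ribbon} identifies the links that they carry. Section~\ref{sec:cut} contains a separator lemma for tangle diagrams. We prove Theorem~\ref{main} in Section~\ref{sec:proof} and end with some questions in Section~\ref{sec:remarks}. We make no attempt to optimize constants.

\section{Unavoidable chains in spatial point sets}\label{sec:chains}

Fix $S$ and choose generic coordinates. The \textit{projection} forgets the third coordinate, and \textit{vertical} means parallel to the third axis. We write $P<Q$ if all points of $P$ have smaller first coordinate $x$ than all points of $Q$.

Let $[p_1,p_2,p_3,p_4]$ be the determinant of four points in homogeneous coordinates, and let $o$ be the point at infinity in the vertical direction. Thus $[p_1,p_2,p_3,o]$ records the orientation of a projected triple. The determinant is affine in each finite point. Hence, if it has a constant nonzero sign on a product of sets, it has the same sign on the product of their convex hulls.

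Let $X,Y_1,\dots,Y_d$ be finite sets, where $d\le3$ and each $Y_i$ satisfies $Y_i<X$ or $X<Y_i$. Put $Y_0=\{o\}$. Disjoint subsets $K_1,\dots,K_m$ of $X$ form a \textit{chain} with respect to $Y_1,\dots,Y_d$ if the following conditions hold.
\begin{enumerate}
\item[(C1)] No vertical plane meets $\conv X$ and two of the sets $\conv Y_1,\dots,\conv Y_d$.
\item[(C2)] For each $0\le i<j\le d$, the sign of $[a,a',y,y']$ is nonzero and is the same for all $a\in K_p$, $a'\in K_q$ with $p<q$, and all $y\in Y_i$, $y'\in Y_j$.
\end{enumerate}
The reverse of a chain is also a chain. We will need the partition theorem of Matou\v{s}ek.

\begin{theorem}[\cite{Ma}]\label{partition}
For $4\le h\le n/2$, any $n$ points in general position in $\mathbb{R}^3$ can be partitioned into classes of size between $h$ and $2h$, each enclosed in an open simplex, so that every plane meets $O((n/h)^{2/3})$ of the simplices.
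\end{theorem}

For integers $\rho,\kappa\ge4$, a \textit{$(\rho,\kappa)$-reservoir} is a set of $\rho^2\kappa$ points to which Theorem~\ref{partition} has been applied twice. The set is divided into \textit{cells} of at least $\rho\kappa$ points, and each cell is divided into \textit{blocks} of at least $\kappa$ points. Any plane meets an $O(\rho^{-1/3})$ fraction of the simplices of the cells, and the same is true for the blocks of any one cell. After shrinking the simplices slightly, we may assume that they are closed and that their vertices, together with $o$, are in general position.

\begin{lemma}\label{chain}
There is a constant $C_*$ with the following property. Let $P,P_1,\dots,P_d$ be disjoint reservoirs, where $d\le3$, each $P_i$ satisfies $P_i<P$ or $P<P_i$, and all parameters $\rho$ are at least $C_*m^{192}$. Choose cells $X,Y_1,\dots,Y_d$ from them uniformly and independently. With probability at least $1-8^{-5}$, some $m$ blocks of $X$ form a chain with respect to $Y_1,\dots,Y_d$.
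\end{lemma}

\begin{proof}
Let $\rho$ be the least of the parameters. Call a pair $(K,K')$ of blocks of $X$ \textit{mixed} if $K=K'$, or if for some $i<j$ the determinant does not have a constant nonzero sign on $K\times K'\times Y_i\times Y_j$. Choose $K$ and $K'$ uniformly and independently among the blocks of $X$.

Suppose that $K\ne K'$ and that the pair is mixed because of $i$ and $j$. Then both signs occur on the vertices of the corresponding simplices, so two quadruples of vertices differing in a single place have opposite signs. Hence one of the simplices is met by one of the at most $4^3$ planes spanned by vertices of the other three, where $Y_0$ has the single vertex $o$. Conditioned on the other three, this has probability $O(\rho^{-1/3})$. Thus the expected fraction of mixed pairs is $O(\rho^{-1/3})$. The same argument, applied to $X\times Y_i\times Y_j\times Y_0$, shows that (C1) fails with probability $O(\rho^{-1/3})$.

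Now assume (C1). Every pair that is not mixed has a \textit{type}, namely the list of its at most six signs. We claim that each type is a transitive relation. Indeed, for $y\in Y_i$ and $y'\in Y_j$, the line $yy'$ misses $\conv X$. So $X$ lies in an open half-space whose boundary contains this line, and the sign of $[a,a',y,y']$ compares the angles of $a$ and $a'$ around the line.

We finish with the labeling argument of \cite{KSTZ}. For each of the at most $64$ types, record at each block the number of blocks in a longest sequence of that type ending there. If there is no chain of $m$ blocks, then at most $m^{64}$ different labels occur. Two blocks with the same label form a mixed pair, so at least an $m^{-64}$ fraction of all pairs are mixed. By Markov's inequality, this has probability $O(m^{64}\rho^{-1/3})$, which is small enough if $C_*$ is large.
\end{proof}

We will apply Lemma~\ref{chain} at all nodes of a tree that is revealed gradually.

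\begin{lemma}\label{online}
Suppose that each node $t$ of a tree of maximum degree three has a reservoir and an integer $m_t$, and that $t$ and its neighbors satisfy the hypotheses of Lemma~\ref{chain} with $m=m_t$. Then we can choose one cell $X_t$ at each node so that every $X_t$ contains a chain of $m_t$ blocks with respect to the neighboring cells. The cells can be chosen one at a time in any order. Each choice uses only the earlier choices and the data within distance two.
\end{lemma}

\begin{proof}
Let $E_t$ be the event that the required chain at $t$ does not exist. It depends on at most four cells. We maintain that its conditional probability is at most $8^{j-5}$ once $j$ of them have been chosen. A new cell affects at most four events. By Markov's inequality, each of these rules out at most one eighth of the options, so a valid choice exists. In the end, every conditional probability is less than one and hence zero.
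\end{proof}

The last lemma of this section lets the tree branch while wasting few points.

\begin{lemma}\label{pools}
Let $n\ge6$ and $N_1\le N_2$. Any $6n+N_1+N_2$ points of $S$ contain disjoint sets $P,P',Q_1,Q_2$ of sizes $n,n,N_1,N_2$ such that $P<P'<Q_1\cup Q_2$ and some vertical plane separates $P\cup Q_1$ from $P'\cup Q_2$.
\end{lemma}

\begin{proof}
We work in the projection. Split the points into $A<B<Q$ with $|A|=4n$ and $|B|=2n$. Let $p$ be a generic point very close to a centerpoint of $A$. Every line through $p$ has at least $4n/3-2\ge n$ points of $A$ strictly on each side. Take lines $\lambda$ and $\lambda'$ through $p$, avoiding all the points, such that exactly $N_1$ points of $Q$ lie below $\lambda$ and exactly $N_1$ lie above $\lambda'$. As $N_1\le N_2$, we may assume that the slope of $\lambda$ is at most that of $\lambda'$. Every point of $B$ is then above $\lambda$ or below $\lambda'$. One of these alternatives holds for at least $n$ points, and the corresponding line gives the separation.
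\end{proof}

\section{Links carried by chains}\label{sec:ribbon}

A \textit{tangle diagram} is a diagram of arcs and closed curves in a disk, with $k\ge2$ \textit{ends} on the boundary circle. We require its union with the circle to be connected. We list the ends in a row, and we regard the diagram as lying below this row.

A \textit{scheme} is a rooted tree in which each node $t$ has at most two children and carries a \textit{row} of $k_t$ ordered \textit{slots}. Each row is divided into intervals called \textit{groups}. The following rules must hold.
\begin{enumerate}
\item A node with one child passes all its slots to that child. A node with two children passes one interval of groups to its first child, and its other slots to its second child.
\item The row of a child consists of the slots passed to it, in the same order, and possibly one \textit{batch}. A batch is a pair of new consecutive groups of equal size. The row of the root is a batch.
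\item A node with a batch has exactly one child, in whose row the middle of the batch is again a boundary between groups.
\item Each leaf $t$ carries a tangle diagram $T_t$ with $k_t$ ends. All groups of a leaf and of its parent are single slots.
\end{enumerate}
The \textit{diagram of the scheme} is drawn as follows. Corresponding slots are joined by parallel strands, the two groups of each batch are joined by nested arcs, and $T_t$ is attached below each leaf $t$. The subtree of a first child is drawn in the gap between the strands going to the second child.

The group boundaries of two adjacent rows divide the strands between them into \textit{cables}. Thus each cable joins one group to one group. The ends of all cables at a node $t$ divide its row into \textit{parts}, and we let $m_t$ be the number of parts plus two. We also prolong each leaf $t$ by a path of \textit{extra nodes} $u$ with $k_u=1$. The length of this path and the numbers $m_u$ are sufficiently large constants depending on $T_t$.

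A \textit{realization} of the scheme assigns a set $X_t\subset S$ to each node, extra nodes included, so that the following hold.
\begin{enumerate}
\item[(R1)] $X_t<X_u$ whenever $u$ is a child of $t$.
\item[(R2)] If $tu$ and $t'u'$ are tree edges with no common node, then $\conv(X_t\cup X_u)$ and $\conv(X_{t'}\cup X_{u'})$ are disjoint.
\item[(R3)] Each $X_t$ contains a chain of $m_t$ blocks with respect to the sets of the neighbors of $t$, and each of these blocks has at least $k_t$ points.
\end{enumerate}
Working down from the root, we reverse chains where necessary to obtain the following property. If $a$ precedes $a'$ in a chain and $b$ precedes $b'$ in an adjacent chain, then
\begin{equation}\label{side}
\text{in the projection, $a'$ and $b'$ lie strictly on the same side of the line $ab$.}
\end{equation}
This is possible by (C2) with $i=0$.

Assign the $i$th part of a row to the $(i+1)$st block of its chain, and select from that block as many points as the part has slots. We use the same letter for a group and for its set of selected points. For each cable, join the points at its two ends by a perfect matching of minimum projected length. Do the same for the two groups of each batch. These matchings have no crossings in the projection. By \eqref{side}, neither do different cables on the same tree edge.

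\begin{lemma}\label{ribbon}
The segments above can be completed, using points of the extra nodes, to a link spanned by $S$. This link is represented by the diagram of the scheme with a braid inserted in each group. The braid in a group $G$ has $O(|G|^2)$ crossings, and it is trivial if $|G|=1$. It is determined by the choices made at the node of $G$, at the neighbors of this node, and at its ancestors.
\end{lemma}

\begin{proof}
We construct a surface through the chains and move the link onto it.

\smallskip
\noindent Step 1: The surface. Pick a point $q_G$ in each group $G$. Also pick a point in the first and in the last block of each chain, and in every block of an extra node. The \textit{spine} of a node is the polygonal path through its picked points in chain order. Let $y$ and $y'$ lie in the convex hulls of the sets of two different neighbors. By (C1) and (C2), the angle around the line $yy'$ is strictly monotone along the spine. The same holds for the vertical line through $y$.

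For each tree edge, move two points monotonically along the two spines from beginning to end, one at a time. Whenever a cable joins $G$ to $G'$, let them be at $q_G$ and $q_{G'}$ simultaneously. The segment between the moving points sweeps out a triangulated disk, which we call a \textit{strip}. By \eqref{side}, the projection is injective on each strip. Two strips with a common spine meet only in that spine. Indeed, their segments $ay$ and $a'y'$ are not coplanar if $a\ne a'$, and they are not collinear if $a=a'$. All other pairs of strips are disjoint by (R2). We choose a positive side of the first strip and continue this choice from each strip to the strips below it.

\smallskip
\noindent Step 2: The leaves. Write $T_t$ as a sequence of cups, caps, and crossings of neighboring strands. On the extra nodes, we draw strands as order-preserving segments between consecutive spines, and we draw cups and caps as edges of spines. The strips there are chosen to contain these segments.

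To draw a crossing, take an edge $aa'$ in the middle of one spine and an edge $bb'$ in the middle of the next. Use the segments $ab'$ and $a'b$. They lie in the tetrahedron $aa'bb'$, which meets the other strips only in $aa'$ and $bb'$. They therefore form one crossing on the strip. We do not control its sign. However, rotating a crossing by a right angle changes its sign, and this rotation can be drawn with one cup before the crossing and one cap after it. So either sign can be produced, and we can draw $T_t$.

\smallskip
\noindent Step 3: Shrinking the groups. For each tree edge, choose a plane $x=\mathrm{const}$ separating its two sets. For each batch, choose a vertical plane that separates the groups before its middle from the groups after it, both in its own row and in the row of the child. Such a plane exists by \eqref{side}.

Let $G$ be a group that does not belong to a leaf. It has two associated planes. One belongs to its outgoing tree edge, and the other belongs to its incoming tree edge or to its batch. Let $\Omega_G$ be the slab or wedge between them that contains $G$. Each point of $G$ is the corner of a two-segment arc running from one plane to the other. Call the ends of these arcs \textit{feet}, and let $\tau_G$ be the union of the arcs. In the projection, the arcs are monotone with respect to the pencil spanned by the two boundary lines of $\Omega_G$, and any two cross at most four times. Hence $\tau_G$ is a braid with $O(|G|^2)$ crossings.

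Let $U_G$ be the union of the sets $\Omega_G\cap\conv(G\cup F)$, where $F$ runs over the far ends of the cables at $G$ and, if $G$ is in a batch, the other group of that batch. This set contains $\tau_G$ and is star-shaped about $q_G$. We check that different sets $U_G$ can meet only in the chosen planes.

For two groups of the same node, hulls along the same tree edge are disjoint by \eqref{side}. Hulls along different tree edges are disjoint by (C2), since a common point would give coplanar points $a,a',y,y'$. The hull of a batch avoids the hulls of the other groups of its node by (C2) with $i=0$, and the two groups of the batch are separated by its plane. For groups of different nodes, (R2) and the same observations leave only hulls that lie along a common tree edge or involve a common group. The relevant portions of these are separated by the plane of a tree edge.

Now shrink $\tau_G$ by a homothety centered at $q_G$, joining each moving foot radially to its original position. This is an isotopy inside $U_G$. We do it for all $G$. The link then consists of a tiny copy of each $\tau_G$, together with cones from the points $q_G$ to the feet.

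Next, consider a cable or batch joining $G$ to $G'$. Contract its feet linearly toward the point where the segment $q_Gq_{G'}$ crosses their plane, and stop just before they arrive. The cones follow the feet and stay in $\conv(G\cup G')$. Cones that belong to different tree edges or batches remain disjoint, for the reasons given above. Cones along one tree edge have crossing-free projections at the beginning and at the end of the motion, with their feet in the same order. This property is expressed by linear inequalities in the feet, so it holds throughout.

Each cable is now a thin band along $q_Gq_{G'}$, and we flatten it vertically onto its strip. We push each batch into the outgoing strip. Near $q_G$, the projections of the incoming and outgoing strips occupy either complementary sectors or the same sector. In the first case, and for the groups of a batch, the braid on the surface is the projected copy of $\tau_G$, read from the positive side. In the second case the surface is folded, and unfolding it adds one half twist on $|G|$ strands. In both cases the braid has the stated properties.

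\smallskip
\noindent Step 4: Flattening the surface. At a node with two children, let $I$ be a subarc of the spine around the groups passed to the first child. Trim the first outgoing strip so that it meets the spine only in $I$. Cut a small notch along $I$ out of the second outgoing strip. No strand is affected.

Working upward from the leaves, we may assume that the surface hanging from $I$ is a disk. Shrink it within itself to a thin collar of $I$, and turn it about $I$ into the notch, without passing through the incoming strip. In the end the link is given by a diagram on one embedded disk, namely the diagram of the scheme with the braids inserted. Any embedded polyhedral disk is ambient isotopic to a horizontal disk with its positive side up. This proves the lemma.
\end{proof}

\section{Cutting tangle diagrams}\label{sec:cut}

Let $T$ be a tangle diagram with $c$ crossings and $k$ ends. A \textit{cut} is a simple arc in the disk that joins two boundary points, is transversal to $T$, and avoids the crossings and ends. Its \textit{length} $\ell$ is the number of points in which it meets $T$. It splits $T$ into two diagrams $T_1$ and $T_2$. We write $c_i$ and $k_i$ for the numbers of crossings and ends of $T_i$.

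\begin{lemma}\label{cut}
There are constants $C_0$ and $\eta>0$ such that every tangle diagram with $c+k>C_0$ has a cut of one of the following types.
\begin{enumerate}
\item[(I)] $k\ge400$, $\ell\le k/100$, and each side of the cut contains at least $0.24k$ ends of $T$.
\item[(II)] $\min(c_1,c_2)\ge\eta(k+\ell)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is no cut of type I. If $k\ge400$, divide the boundary into four arcs, each containing at least $0.24k$ ends. View $T$ as a plane graph whose vertices are the crossings and the ends. By Menger's theorem and planar duality, each pair of opposite arcs is joined by more than $k/100$ edge-disjoint paths in $T$. Every path of one family meets every path of the other at a crossing, and each crossing lies on at most two paths of each family. Hence $(k/100)^2\le4c$. Whether or not $k\ge400$, we conclude that $c$ is large and $k=O(\sqrt c)$.

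Contract the boundary circle to a single vertex and apply Miller's cycle separator theorem \cite{Mil}. It gives a simple closed curve that meets the graph in $O(\sqrt c)$ vertices and has at most $2c/3$ crossings on either side. Push this curve off the vertices. We obtain a simple closed curve $\Gamma$ inside the disk that meets $T$ in $O(\sqrt c)$ points and has at least $c/4$ crossings on each side.

The curve $\Gamma$ may be far from the boundary, so we use breadth-first levels as in \cite{LT}. Let $D$ be the plane dual of the union of $T$ and the boundary circle, rooted at the outer face. The faces of $D$ are a quadrilateral around each crossing and a triangle at the root around each end. Let $D_r$ be the subgraph induced by the vertices within distance $r$ of the root. Let $d$ be the least distance from the root of a face of $T$ met by $\Gamma$.

For $1\le r<d$, the curve $\Gamma$ and its interior lie in one face $H_r$ of $D_r$. Let $\ell_r\ge1$ be the length of the boundary walk of $H_r$, and let $W_r\le3c/4$ be the number of crossings outside $H_r$. Each edge of this walk borders a quadrilateral inside $H_r$, and this quadrilateral is a face of $D_{r+2}$. Therefore
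\begin{equation*}
W_{r+2}-W_r\ge\ell_r/4\qquad\text{whenever } r+2<d.
\end{equation*}
Let $j$ be the least positive integer such that $2j+1\ge d$ or $\ell_{2j+1}\le j$. Summing the last inequality, we get $W_{2i+1}\ge i^2/8$ for all $i\le j$ with $2i+1<d$.

\smallskip
\noindent Case 1. Suppose that $2j+1\ge d$. Then $(j-1)^2\le8c$, so $d=O(\sqrt c)$. Join $\Gamma$ to the boundary by a shortest dual path, and double this path. We obtain a cut of length $O(\sqrt c)$ with at least $c/4$ crossings on each side. It is of type II.

\smallskip
\noindent Case 2. Suppose that $2j+1<d$, and put $W=W_{2j+1}\ge j^2/8$. Take a closed curve just inside the boundary of $H_{2j+1}$, and join it to the boundary circle in the same way. The resulting cut has length $\ell\le5j=O(\sqrt W)$. Its outer side contains $W$ crossings and all ends of $T$, and $\min(c_1,c_2)\ge W/3$.

It remains to show that $k=O(\sqrt W)$. This is clear if $k<400$. Otherwise, at least $k/100-\ell$ paths of each of our two families avoid the cut and so lie on its outer side. The earlier count gives $k/100-\ell\le2\sqrt W$. Thus the cut is of type II.
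\end{proof}

\section{Construction: Proof of Theorem~\ref{main}}\label{sec:proof}

Set $\delta=1/2000$ and $\gamma=1-\delta/4$. We use the potential
\begin{equation*}
\Phi(c,k)=2c-c^{\gamma}+\epsilon k^{2\gamma},
\end{equation*}
where $\epsilon>0$ is a small constant. Increasing the integer $c$ by one increases $\Phi$ by between one and two.

Let $s_0\ge C_0$ be a large constant, to be chosen after $\epsilon$. Put $w(k)=\lceil k^{1-2\delta}\rceil$ for $k>s_0$, and $w(k)=1$ otherwise. We may assume that $w(k)\le k/1000$ for $k>s_0$. The \textit{standard groups} of a row of $k$ slots are consecutive intervals of size $w(k)$, the last one possibly smaller.

\begin{claim}\label{potential}
Every tangle diagram with $c+k>C_0$ has a cut whose endpoints do not lie inside standard groups and which satisfies, with $s=k+2\ell$,
\begin{equation*}
\Phi(c_1,k_1)+\Phi(c_2,k_2)\le\Phi(c,k)-\epsilon s^{2\gamma}/40.
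\end{equation*}
\end{claim}

\begin{proof}
Take the cut from Lemma~\ref{cut}, and slide its endpoints along the boundary to the next gaps between groups. Each endpoint passes at most $k/1000$ ends, and $c_1,c_2$ do not change. By concavity,
\begin{equation*}
c_1^\gamma+c_2^\gamma-c^\gamma\ge(1-\gamma)\min(c_1,c_2)^\gamma.
\end{equation*}
For a cut of type I, we have $s\le2k$ and, by convexity,
\begin{equation*}
k_1^{2\gamma}+k_2^{2\gamma}\le(0.78^{2\gamma}+0.26^{2\gamma})k^{2\gamma}\le0.9k^{2\gamma}.
\end{equation*}
The claim follows in this case. For a cut of type II, we have $\min(c_1,c_2)\ge\eta s^2/9$ and $k_1,k_2\le s$. The potential then drops by at least $((1-\gamma)(\eta/9)^\gamma-2\epsilon)s^{2\gamma}$, which suffices if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We grow a scheme and its realization together. Each open branch of the tree has a \textit{task}. This is a tangle diagram $T$, with $c$ crossings and $k$ ends, that must be represented below that branch. Every task begins with a path of ten nodes, each having $k$ slots and standard groups.

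The link $L$ has a connected diagram with at most $\crn(L)+2\mu(L)$ crossings. Cutting it open at an outer edge gives the first task, with $k=2$. We place this task below a root whose row is a batch of two slots.

\smallskip
\noindent\textbf{Splitting a task.} If $c+k\le C_0$, we make the tenth node a leaf carrying $T$. Its groups are single slots, since $k\le s_0$.

Otherwise, take the cut from Claim~\ref{potential}. Pull the $\ell$ strands that it meets, one after another, along the cut to its first endpoint. This presents $T$ as a family of $\ell$ nested arcs inserted into the row, followed by $T_1$ and $T_2$. One of these diagrams is attached to an interval of the enlarged row, and the other is attached to the remaining slots. The interval is bounded by two \textit{marked gaps}: the center of the nested arcs and the second endpoint of the cut.

We insert the nested arcs in successive batches, outermost first, using one new node for each batch. Each batch contains $\lceil s^{1-\delta}\rceil$ arcs if $s>s_0$, and one arc otherwise. The last batch may be smaller. After the batches we add a node with two children, which divides the row at the marked gaps. At each of these new nodes, the two groups of the current batch, if there is one, are kept whole. The other slots are divided into as few groups of size at most $w(s)$ as possible, with group boundaries at both marked gaps. Each of the two children begins a new task.

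Consider the braids that Lemma~\ref{ribbon} inserts at the nodes of the current task. If $s\le s_0$, they are all trivial. If $s>s_0$, there are $O(s^\delta)$ nodes, and each contributes
\begin{equation*}
O\bigl(s\,w(s)+s^{2-2\delta}\bigr)=O(s^{2-2\delta})
\end{equation*}
crossings. So the total number of crossings is at most an integer $E$, where $E=0$ for $s\le s_0$, and $E\le C_1s^{2-\delta}$ with $C_1$ independent of $s_0$.

No group straddles a marked gap, so every braid can be slid down to one of the two children. Let $\beta_i$ be the product of the braids that reach the child corresponding to $T_i$. We give this child the task $\beta_i^{-1}T_i$, which has at most $c_i+E$ crossings. If both new tasks are represented correctly, then so is $T$.

Since $2-\delta<2\gamma$, we can choose $s_0$ so large that $4E\le\epsilon s^{2\gamma}/80$ for all $s$. Then
\begin{equation}\label{gain}
\Phi(c_1+E,k_1)+\Phi(c_2+E,k_2)\le\Phi(c,k)-\epsilon s^{2\gamma}/80.
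\end{equation}
In particular, the process terminates. From now on, implicit constants may depend on $s_0$.

\smallskip
\noindent\textbf{Allocating the points.} Give each node $t$ a $(\rho_t,\max(k_t,4))$-reservoir. Here $\rho_t=\lceil C_*m^{192}\rceil$, where $m$ is the largest value of $m_u$ over $t$ and its neighbors, and we assume $C_*\ge4$. The size of a reservoir thus depends only on the rows within distance two.

Consider a task that is split. Its rows and the first ten rows of its children have at most $s$ slots and $O(s^{2\delta})$ groups. Hence the reservoirs of its nodes, apart from the first three, together with the first three reservoirs of each child, contain
\begin{equation}\label{cost}
O\bigl(s^{\delta}\cdot s\cdot s^{768\delta}\bigr)=O(s^{3/2})
\end{equation}
points in total. For a task that ends in a leaf, the nodes after the first three, including the extra nodes, need $O(1)$ points.

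Each task receives a \textit{pool}. It contains enough points for the first three reservoirs of the task and at least $\Lambda\Phi(c,k)$ further points, where $\Lambda$ is a large constant. Along a path, the nodes take their reservoirs from the pool in increasing order of $x$. A task that ends in a leaf has enough points, since $\Phi\ge\epsilon$.

At a branching node we apply Lemma~\ref{pools} to the rest of the pool, with $n=O(s^{3/2})$. The two numbers $N_i$ are the pool sizes required for tasks with parameters $(c_1+E,k_1)$ and $(c_2+E,k_2)$, in increasing order. These numbers are known before the braids are. The branching node takes its reservoir from $P$, and the sets $Q_1$ and $Q_2$ become the new pools. The child with pool $Q_2$ takes its first reservoir from $P'$ instead of $Q_2$. Surplus points are discarded. Since $3/2<2\gamma$, inequalities \eqref{gain} and \eqref{cost} show that there are enough points if $\Lambda$ is large.

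Any choice of cells from these reservoirs satisfies (R1). To check (R2), take two tree edges with no common node. If one lies below the other, they are separated by a plane $x=\mathrm{const}$. Otherwise, they lie in different branches at some branching node. If one of them joins this node to the child with reservoir in $P'$, then the other has both reservoirs in $Q_1$, and again a plane $x=\mathrm{const}$ separates them. In the remaining case, the vertical plane of Lemma~\ref{pools} separates them.

\smallskip
\noindent\textbf{The order of the choices.} We choose the cells by Lemma~\ref{online}, which gives (R3). We must check that the braids of a task can be determined before the diagrams of its children are needed.

The braid at a node depends on the selected points at its neighbors and ancestors. Selecting points at a node requires the cells within distance one. Choosing a cell requires the reservoirs within distance two, and the size of a reservoir depends on the rows within distance two. Thus all braids of a task can be determined from information that reaches at most six nodes into each child. The first ten rows of a child depend only on $k_i$, and its pool has already been allocated. So we can find $\beta_1$ and $\beta_2$ first, and only then decide how to split the two new tasks.

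By Lemma~\ref{ribbon}, the completed construction is a copy of $L$ spanned by $S$. The number of points that it requires is at most
\begin{equation*}
\Lambda\,\Phi\bigl(\crn(L)+2\mu(L),2\bigr)+O(1)=O\bigl(\crn(L)+\mu(L)\bigr).\qedhere
\end{equation*}
\end{proof}

\section{Related problems and concluding remarks}\label{sec:remarks}

\noindent\textbf{1.} The \textit{stick number} $s(K)$ is the least number of vertices of a polygon representing the knot $K$. A polygon with $n$ vertices has a diagram with $O(n^2)$ crossings, so Theorem~\ref{main} gives $s(K)\le R(K)=O(s(K)^2)$. Our result determines the worst-case growth of $R(K)$ in terms of the crossing number, but not its order of magnitude for every individual knot. We do not know whether $R(K)=O(s(K))$.

\medskip

\noindent\textbf{2.} Negami's theorem in \cite{Ne98} also applies to curved embeddings whose projections are simple drawings. Our proof uses straight edges in an essential way, both in Theorem~\ref{partition} and in the convexity arguments of Section~\ref{sec:ribbon}. It would be interesting to decide whether polynomially many vertices suffice in that setting.

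\end{document}
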